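\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Integrable vorticity up to a no-slip boundary]{Integrability of the Vorticity up to a No-Slip Boundary for Weak Solutions of the Navier--Stokes Equations}
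\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the absence of boundaries, the energy of a three-dimensional Navier--Stokes flow controls the growth of the $L^1$ norm of its vorticity, by an estimate of Constantin. We prove such an estimate in every smooth bounded domain with the no-slip condition, where the wall creates vorticity. Each weak solution of finite energy is continuous in $W^{1,1}_0$ at all positive times, singular or not, and the bound depends on the viscosity as it does on the torus. We also extend up to the wall the $L^1W^{2,1}$ estimate of the pressure and the Constantin--Fefferman estimate of the direction of vorticity.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^3$ be a bounded domain with smooth boundary $\G$ and outer normal $n$. We study the system
\begin{equation}\label{e:nse}
\p_t u+u\cdot\n u-\nu\Delta u+\n p=0,\qquad \dv u=0\qquad\text{in } Q=\Om\times(0,T),
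\end{equation}
\begin{equation}\label{e:bc}
u=0\quad\text{on }\Sigma=\G\times(0,T),\qquad u(0)=u_0,
\end{equation}
for the velocity $u$ and the pressure $p$ of a fluid with viscosity $\nu>0$. The pressure is normalized to have mean zero, and $\omega=\curl u$ denotes the vorticity.

The solutions of Leray \cite{Leray} and Hopf \cite{Hopf} belong to $L^\infty L^2\cap L^2H^1_0$. This class controls a derivative of $u$ only on average in time. On the torus or the whole space, there is also a bound that holds uniformly in time. Indeed, the vorticity equation implies $(\p_t+u\cdot\n-\nu\Delta)|\omega|\le|\omega||\n u|$, and integration gives
\begin{equation}\label{e:constantin}
\sup_t\|\omega(t)\|_{L^1}\le\|\omega(0)\|_{L^1}+C\nu^{-1}\|u_0\|_{L^2}^2 .
\end{equation}
This is one of the few a priori estimates for large solutions that use the transport structure beyond the energy balance. The question addressed here is whether it survives in the presence of a solid wall. The obstacle is a physical one. As explained by Lighthill \cite{Lighthill}, a no-slip wall emits vorticity at a rate given, to leading order, by $n\times\n p$. The same integration therefore produces the additional term
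\begin{equation}\label{e:flux}
\int_0^T\!\!\int_\G|n\times\n p|\,d\sigma\,dt,
\end{equation}
which involves the boundary values of second derivatives of $u$.

We first recall what is known. Estimate \eqref{e:constantin} is due to Constantin \cite{Constantin}, who used it to study the area of level sets of the vorticity. Constantin and Fefferman \cite{CF} observed that the same computation bounds $\nu\iint|\omega||\n\xi|^2$, where $\xi=\omega/|\omega|$. Coifman, Lions, Meyer, and Semmes \cite{CLMS} proved that $\n^2p\in L^1L^1$ on the whole space; see the book of Lions \cite[Chapter 3]{Lions} for this circle of estimates. Vasseur and Yang \cite{VY1} obtained interior bounds for derivatives of the vorticity by a different method. None of these arguments reaches a no-slip boundary.

In domains, the basic tool is maximal regularity for the Stokes system \cite{Solonnikov,SvW,GS}. For regular data it gives
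\begin{equation}\label{e:svw}
\p_tu,\ \n^2u,\ \n p\in L^sL^r,\qquad \frac2s+\frac3r=4,\quad 1<s<2 .
\end{equation}
This does not assign integrable boundary values to $\n p$, and it controls only $2-2/s<1$ derivatives of $u$ uniformly in time. Vasseur and Yang \cite{VY2} estimated local averages of the vorticity on the wall, in connection with the inviscid limit. In the half-plane, where weak solutions of finite energy are smooth, the vorticity formulation and its $L^1$ theory were developed by Maekawa \cite{Maekawa} and Abe \cite{Abe}. We know of no earlier bound for \eqref{e:flux}, or of an analogue of \eqref{e:constantin}, for large three-dimensional flows with the no-slip condition.

In this paper we show that the total production of vorticity at the wall is controlled by the energy, and we deduce all three of the estimates above. No energy inequality, local or global, is assumed. Fix $1<q\le5/4$ and put
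\[
\cE=\|u\|_{L^\infty L^2}^2+\nu\|\n u\|_{L^2(Q)}^2,\qquad
\cN=\|\n u_0\|_{L^q}+\nu^{-1}\cE .
\]
For a Leray--Hopf solution, $\cE\le\frac32\|u_0\|_{L^2}^2$. In the next two statements, $C$ depends only on $\Om$, $q$, and an upper bound for $\nu T$.

\begin{theorem}\label{t:main}
Let $u\in C_w([0,T];L^2)\cap L^2(0,T;H^1_0)$ be a weak solution of \eqref{e:nse}--\eqref{e:bc} with $u_0\in L^2\cap W^{1,q}_0$. Then $u\in C([0,T];W^{1,1}_0(\Om))$, and
\begin{equation}\label{e:main}
\max_{0\le t\le T}\|\n u(t)\|_{L^1(\Om)}+\nu\iint_{\{\omega\ne0\}}|\omega|\,|\n\xi|^2\,dx\,dt\le C\cN .
\end{equation}
\end{theorem}

Here $\n\xi$ is defined almost everywhere on $\{\omega\neq0\}$ by the quotient rule. In particular, the vorticity does not concentrate in $L^1$ at a singular time, either in the interior or at the wall, and the no-slip condition holds in the sense of traces at every time. The main step is the following estimate of the pressure.

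\begin{theorem}\label{t:pressure}
Under the assumptions of Theorem~\ref{t:main},
\begin{equation}\label{e:pressure}
\int_0^T\Big(\|p(t)\|_{W^{2,1}(\Om)}+\|\n p(t)\|_{L^1(\G)}\Big)\,dt\le C\cN .
\end{equation}
\end{theorem}

By Sobolev embedding, \eqref{e:pressure} gives $\n p\in L^1L^{3/2}$, the endpoint $s=1$ of \eqref{e:svw} for the pressure. If $u_0$ is only in $L^2$, both theorems can be applied from almost any positive time. Thus every weak solution of finite energy lies in $C((0,T];W^{1,1}_0)$, and its pressure lies in $L^1(\tau,T;W^{2,1})$ for each $\tau>0$.

The proof rests on one observation. A force acting at distance $d$ from the wall produces a wall pressure gradient whose space-time integral is of order $1/d$ times the integral of the force. The no-slip condition supplies exactly this weight, since $|u\cdot\n u|/d$ is integrable by Hardy's inequality. We collect the standard facts that we need in Section~\ref{s:setup}. The weighted estimate and Theorem~\ref{t:pressure} are proved in Section~\ref{s:pressure}. In Section~\ref{s:transport} we justify $L^1$ estimates across singular times, and in Section~\ref{s:proof} we prove Theorem~\ref{t:main}.

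\section{Setup}\label{s:setup}

A weak solution is a divergence-free field in the class of Theorem~\ref{t:main} that attains the datum $u_0$ and satisfies \eqref{e:nse} against divergence-free test fields with compact support. The substitution $u=\nu\tilde u(x,\nu t)$, $p=\nu^2\tilde p(x,\nu t)$ multiplies each side of \eqref{e:main} and \eqref{e:pressure} by $\nu$. We therefore assume from now on that $\nu=1$. The notation $A\lesssim B$ allows a constant that depends on $\Om$, $q$, and an upper bound for $T$.

\subsection{Coordinates near the wall}
Let $d(x)=\operatorname{dist}(x,\G)$ and $N=\n d$. For some $\delta\in(0,1)$, the map $(x',y)\mapsto x'-y\,n(x')$ is a diffeomorphism from $\G\times[0,2\delta]$ onto $\{x\in\overline\Om:d\le2\delta\}$. In these coordinates $y=d$ and $\p_y=N\cdot\n$. The Euclidean metric is $dy^2+\gamma_y$, where $\gamma_y$ is a smooth family of metrics on $\G$, and the volume element is $J\,d\sigma\,dy$. Hence
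\[
\Delta=\p_y^2+(\p_y\log J)\,\p_y+\Delta_{\gamma_y}.
\]
We write $\n_\G,\dv_\G,\Delta_\G$ for the operators of the induced metric $\gamma_0$, and we set $\Delta_0=\p_y^2+\Delta_\G$.

Fix smooth functions $\chi,\chi_*$ of $d$ such that $\chi^2+\chi_*^2=1$, with $\chi=1$ for $d\le\delta/2$ and $\chi=0$ for $d\ge\delta$. The field $X=\chi N$ is smooth on $\overline\Om$. We will use Hardy's inequality
\begin{equation}\label{e:hardy}
\|g/d\|_{L^r}\le C(\Om,r)\|\n g\|_{L^r},\qquad g\in W^{1,r}_0(\Om),\quad 1<r<\infty .
\end{equation}

\subsection{The Stokes system}
Let $F\in L^q(\Om\times(0,\infty))$, and let $v_0\in W^{1,q}_0$ be divergence-free. By \cite{Solonnikov,Giga,GS}, the problem
\begin{equation}\label{e:stokes}
\p_tv-\Delta v+\n p=F,\qquad \dv v=0,\qquad v|_\G=0,\qquad v(0)=v_0
\end{equation}
has a unique solution with
\begin{equation}\label{e:maxreg}
\|\p_tv\|_{L^qL^q}+\|v\|_{L^qW^{2,q}}+\|p\|_{L^qW^{1,q}}\lesssim\|F\|_{L^qL^q}+\|\n v_0\|_{L^q},
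\end{equation}
where the time interval is $(0,\infty)$. A weak solution $u$ agrees on $(0,T)$ with this solution for $v_0=u_0$ and $F=-u\cdot\n u$, extended by zero for $t>T$; see \cite{SvW,GS}. By H\"older's inequality and \eqref{e:hardy}, this force satisfies
\begin{equation}\label{e:force}
\|F\|_{L^q(Q)}\lesssim\|u\|_{L^{10/3}(Q)}\|\n u\|_{L^2(Q)}\lesssim\cE,
\qquad
\|F/d\|_{L^1(Q)}\lesssim\|\n u\|_{L^2(Q)}^2\le\cE .
\end{equation}
In particular, the left side of \eqref{e:maxreg} for $(u,p)$ is $\lesssim\cN$.

\subsection{Frequency decomposition on the wall}
Let $\Lambda=\sqrt{-\Delta_\G}$. For smooth $m$ supported in $[1/4,4]$ and $\lambda\ge1$, we have
\begin{equation}\label{e:mult}
\begin{split}
\|m(\Lambda/\lambda)g\|_{L^1(\G)}&\lesssim\|m\|_{C^{l}}\|g\|_{L^1(\G)},\\
\|m(\Lambda/\lambda)\dv_\G b\|_{L^1(\G)}&\lesssim\lambda\|m\|_{C^{l}}\|b\|_{L^1(\G)},
\end{split}
\end{equation}
with a fixed integer $l$. For each $m$, these bounds follow from the kernel estimates of \cite{GM1}. The dependence on finitely many derivatives of $m$ then follows from the uniform boundedness principle.

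Choose a smooth $\psi$ supported in $[1/2,2]$ with $\sum_{j\in\mathbb Z}\psi(2^{-j}\,\cdot)=1$ on $(0,\infty)$. Put $\lambda_j=2^j$ and $\Pi_j=\psi(\Lambda/\lambda_j)$. By \cite{GM2}, the usual norm of the Besov space $B^1_{1,1}(\G)$ is equivalent to
\begin{equation}\label{e:besov}
\|g\|_{L^1(\G)}+\sum_{j\ge1}\lambda_j\|\Pi_jg\|_{L^1(\G)} .
\end{equation}
We need two properties of this space.
\begin{itemize}
\item[(B1)] The trace operator is bounded from $W^{2,1}(\Om)$ to $B^1_{1,1}(\G)$. This is Uspenski\u\i's theorem; see \cite{MR}.
\item[(B2)] Harmonic extension is bounded from $B^1_{1,1}(\G)$ to $B^2_{1,1}(\Om)\subset W^{2,1}(\Om)$; see \cite{FR}.
\end{itemize}

\section{The pressure on the wall}\label{s:pressure}

Most of this section is devoted to the following linear estimate.

\begin{proposition}\label{p:wall}
Let $(v,p)$ be the solution of \eqref{e:stokes}, where $F\in L^q$ vanishes for $t>T$ and $F/d\in L^1(Q)$. Then
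\[
\int_0^T\|p(t)|_\G\|_{B^1_{1,1}(\G)}\,dt\lesssim A:=\|F/d\|_{L^1(Q)}+\|F\|_{L^q(Q)}+\|\n v_0\|_{L^q}.
\]
\end{proposition}

We first derive two scalar equations on the cylinder $\G\times(0,\infty)$, in which the curvature of the wall appears only through error terms controlled by \eqref{e:maxreg}. We then solve these equations for the boundary value of the pressure. This computation is modeled on the classical half-space formulas \cite{Solonnikov,Ukai}. Finally, we estimate each dyadic block in $L^1$ in time, as in the theory of maximal regularity in Besov spaces \cite{DM}.

\subsection{Reduction to a cylinder}
Put
\[
w=X\cdot v,\qquad w_0=X\cdot v_0,\qquad \pi=\chi p,\qquad a=X\cdot F .
\]
We regard these as functions on $\G\times(0,\infty)$ that vanish for $y\ge\delta$.

\begin{lemma}\label{l:cylinder}
We have $w=\p_yw=0$ at $y=0$, and
\begin{align}
(\p_t-\Delta_0)w+\p_y\pi&=a+f,\label{e:w}\\
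\Delta_0\pi&=\p_ya+\dv_\G b+g.\label{e:pi}
\end{align}
The functions $a,b,g,f/y$ vanish for $y\ge\delta$ and belong to $L^q$ on $\G\times(0,\delta)\times(0,\infty)$. On the time interval $(0,T)$,
\begin{equation}\label{e:errors}
\|a/y\|_{L^1}+\|b/y\|_{L^1}+\|g\|_{L^q}+\|f/y\|_{L^q}+\|w_0/y\|_{L^q}\lesssim A .
\end{equation}
\end{lemma}

\begin{proof}
Since $v=0$ on $\G$, we have $\p_iv_j=N_i\,\p_yv_j$ there. Also $N\cdot\n N=0$. It follows that on $\G$,
\begin{equation}\label{e:traces}
w=0,\qquad \p_yw=N\cdot\p_yv=\dv v=0,\qquad \p_iX_j\,\p_iv_j=0 .
\end{equation}
The scalar product of \eqref{e:stokes} with $X$ gives \eqref{e:w} with $f=f_1+f_2$, where
\[
f_1=\chi'p-2\,\p_iX_j\,\p_iv_j-v\cdot\Delta X+(\p_y\log J)\,\p_yw,\qquad
f_2=(\Delta_{\gamma_y}-\Delta_\G)w .
\]
By \eqref{e:traces}, $f_1(t)\in W^{1,q}_0(\Om)$ for almost every $t$, so Hardy's inequality applies to it. The coefficients of $\Delta_{\gamma_y}-\Delta_\G$ are $O(y)$. Therefore
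\[
\|f(t)/y\|_{L^q}\lesssim\|v(t)\|_{W^{2,q}}+\|p(t)\|_{W^{1,q}} .
\]

Next, the field $V=\n p-F$ is divergence-free in the sense of distributions. Let $V^y$ and $V^\G$ be its components along the two factors of $\G\times(0,2\delta)$. Then
\[
\p_yV^y+\dv_\G V^\G=-V\cdot\n\log J,\qquad V^y=\p_yp-N\cdot F,\qquad V^\G=\n_{\gamma_y}p-F^\G .
\]
Multiplication by $\chi$ gives \eqref{e:pi} with
\[
b=\chi F^\G+\chi(\n_\G p-\n_{\gamma_y}p),\qquad g=\p_y(\chi'p)+\chi'V^y-\chi V\cdot\n\log J .
\]
Thus $|b|\lesssim|F|+y|\n p|$ and $|g|\lesssim|F|+|p|+|\n p|$. The stated bounds follow from \eqref{e:maxreg} and \eqref{e:hardy}.
\end{proof}

\subsection{A formula for the boundary value}
For $y>0$, let
\[
K(y,t)=\frac{y}{\sqrt{4\boldsymbol\pi}\;t^{3/2}}\,e^{-y^2/4t},
\]
where $\boldsymbol\pi=3.14\ldots$, be the boundary kernel of the heat equation on the half-line. It satisfies
\begin{equation}\label{e:K}
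\int_0^\infty K(y,t)e^{-\mu t}\,dt=e^{-y\sqrt\mu}\quad(\mu\ge0),\qquad |\p_yK(y,t)|\le\frac Cy\,K(y/2,t).
\end{equation}
Define the following operators on functions of $(x',t)\in\G\times(0,\infty)$:
\[
\cK(y)h(t)=\int_0^tK(y,t-\tau)\,e^{-(t-\tau)\Lambda^2}h(\tau)\,d\tau,\qquad
\cD(y)=\int_0^ye^{-(y-z)\Lambda}\,\cK(z)\,dz,
\]
\[
\cL(y)=e^{-y\Lambda}+\Lambda\cD(y),\qquad \cM(y)=\cL(y)-\cK(y).
\]
The operators $\cK$ and $\p_y\cK$ are convolutions in time with integrable kernels. They can therefore also be applied to $w_0\delta_0$, where $\delta_0$ is the Dirac mass at $t=0$.

\begin{lemma}\label{l:formula}
For every $j\ge1$,
\begin{equation}\label{e:formula}
-\Lambda\Pi_j(p|_\G)=\int_0^\delta\Big[\Lambda\cL\,\Pi_ja+\cM\,\Pi_j(\dv_\G b+g)+(\Lambda\cK-\p_y\cK)\,\Pi_j(f+w_0\delta_0)\Big]dy .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove the identity for the coefficient of one eigenfunction of $\Lambda$, with eigenvalue $k>0$. Let a hat denote the Laplace transform in time of this coefficient, at a point $s>0$. We keep the notation $w_0$ for the coefficient of $w_0$, and we put $\kappa=\sqrt{s+k^2}$. By \eqref{e:K}, the operators $\cK,\cD,\cL,\cM$ become multiplication by
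\[
e^{-\kappa y},\qquad D=\frac{e^{-ky}-e^{-\kappa y}}{\kappa-k},\qquad L=e^{-ky}+kD,\qquad M=L-e^{-\kappa y}.
\]
Since $D'=e^{-\kappa y}-kD$, we have
\begin{equation}\label{e:LM}
L(0)=1,\qquad M(0)=0,\qquad L'=-kM,\qquad M'=(\kappa+k)e^{-\kappa y}-kL .
\end{equation}

Write $r=\dv_\G b+g$. Equations \eqref{e:w} and \eqref{e:pi} become
\[
\kappa^2\hat w-\hat w''+\hat\pi'=\hat a+\hat f+w_0,\qquad (\hat\pi'-\hat a)'=k^2\hat\pi+\hat r .
\]
Here $\hat w\in W^{2,q}(0,\infty)$ and $\hat\pi,\ \hat\pi'-\hat a\in W^{1,q}(0,\infty)$, and all of these functions vanish for $y\ge\delta$. Integrate the first equation against $e^{-\kappa y}$. Since $\hat w(0)=\hat w'(0)=0$, the terms containing $\hat w$ cancel, and
\begin{equation}\label{e:first}
\int e^{-\kappa y}(\hat\pi'-\hat a)\,dy=\int e^{-\kappa y}(\hat f+w_0)\,dy .
\end{equation}
Now integrate the second equation against $M$. By \eqref{e:LM},
\begin{align*}
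\int M\hat r\,dy&=-\int M'(\hat\pi'-\hat a)\,dy+k\int L'\hat\pi\,dy\\
&=-(\kappa+k)\int e^{-\kappa y}(\hat\pi'-\hat a)\,dy-k\int L\hat a\,dy-k\hat\pi(0).
\end{align*}
Together with \eqref{e:first}, this gives
\[
-k\hat\pi(0)=\int\Big[kL\hat a+M\hat r+(\kappa+k)e^{-\kappa y}(\hat f+w_0)\Big]dy,
\]
which is the transform of \eqref{e:formula}. By \eqref{e:K} and Lemma~\ref{l:cylinder}, both sides of \eqref{e:formula} are absolutely integrable against $e^{-st}dt$ for every $s>0$. The uniqueness theorem for the Laplace transform completes the proof.
\end{proof}

Note that $\p_y\cK$ does not act on $a$ in \eqref{e:formula}. This cancellation is essential. Such a term would cost a factor $|\log y|$ below, and for $a/y$ we have only an $L^1$ bound.

\subsection{Summation over frequencies}
We now prove Proposition~\ref{p:wall}. Let $E_j$ be the span of the eigenfunctions of $\Lambda$ with eigenvalues in $[\lambda_j/2,2\lambda_j]$, equipped with the norm of $L^1(\G)$. By \eqref{e:mult}, we have the following bounds for operators on $E_j$:
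\[
\|\Lambda^{\pm1}\|\lesssim\lambda_j^{\pm1},\qquad \|e^{-y\Lambda}\|\lesssim e^{-c\lambda_jy},\qquad \|e^{-t\Lambda^2}\|\lesssim e^{-c\lambda_j^2t}.
\]
The constant $c>0$ may decrease from line to line. Young's inequality and \eqref{e:K} then give, on $L^1(0,T;E_j)$,
\[
\|\cK(y)\|+y\|\p_y\cK(y)\|\lesssim e^{-c\lambda_jy},\qquad \|\cD(y)\|\lesssim ye^{-c\lambda_jy}.
\]
The first bound also holds when the argument is a Dirac mass in time. Absorbing the factors $\lambda_jy$ into the exponential, we obtain
\[
\|\cL(y)\|+\|\cM(y)\|+y\|\Lambda\cK(y)-\p_y\cK(y)\|\lesssim e^{-c\lambda_jy}.
\]
We insert this in \eqref{e:formula} and use the second bound in \eqref{e:mult}. The result is
\begin{equation}\label{e:block}
\lambda_j\|\Pi_j(p|_\G)\|_{L^1(\Sigma)}\lesssim\int_0^\delta e^{-c\lambda_jy}\big(\lambda_jH_1(y)+H_2(y)\big)\,dy,
\end{equation}
where
\begin{align*}
H_1(y)&=\|a(y)\|_{L^1(\Sigma)}+\|b(y)\|_{L^1(\Sigma)},\\
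H_2(y)&=\|g(y)\|_{L^1(\Sigma)}+y^{-1}\|f(y)\|_{L^1(\Sigma)}+y^{-1}\|w_0(y)\|_{L^1(\G)}.
\end{align*}
Since
\[
\sum_{j\ge1}\lambda_je^{-c\lambda_jy}\lesssim\frac1y,\qquad \sum_{j\ge1}e^{-c\lambda_jy}\lesssim1+|\log y|,
\]
the sum of \eqref{e:block} over $j$ is bounded by a multiple of
\[
\int_0^\delta\frac{H_1(y)}y\,dy+\int_0^\delta(1+|\log y|)H_2(y)\,dy
\lesssim\|H_1/y\|_{L^1(0,\delta)}+\|H_2\|_{L^q(0,\delta)}\lesssim A .
\]
Here we used $q>1$ and \eqref{e:errors}. The remaining term in \eqref{e:besov} satisfies $\|p\|_{L^1(\Sigma)}\lesssim A$, by \eqref{e:maxreg} and the trace theorem. This proves the proposition. \qed

\subsection{Proof of Theorem~\ref{t:pressure}}
Extend $u(t)$ by zero to a divergence-free field in $H^1(\R^3)$, and let $P=(-\Delta)^{-1}\p_i\p_j(u_iu_j)$ be the corresponding pressure on the whole space. By \cite{CLMS}, the function $-\Delta P=\p_iu_j\,\p_ju_i$ lies in the Hardy space $\mathcal H^1(\R^3)$, with norm at most $C\|\n u\|_{L^2}^2$. The Riesz transforms are bounded on $\mathcal H^1$, $L^{3/2}$, and $L^3$, so
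\[
\|P\|_{L^3}+\|\n P\|_{L^{3/2}}+\|\n^2P\|_{L^1}\lesssim\|\n u\|_{L^2}^2 .
\]
For almost every $t$, the difference $p-P$ is harmonic in $\Om$ and belongs to $W^{1,q}(\Om)$. It is therefore the harmonic extension of its trace. By (B1) and (B2),
\[
\|p\|_{W^{2,1}(\Om)}\lesssim\|p|_\G\|_{B^1_{1,1}(\G)}+\|P\|_{W^{2,1}(\Om)}\lesssim\|p|_\G\|_{B^1_{1,1}(\G)}+\|\n u\|_{L^2}^2 .
\]
We integrate in time and apply Proposition~\ref{p:wall} with \eqref{e:force}. This bounds the first term in \eqref{e:pressure}. The second is bounded by the first, since $W^{1,1}(\Om)$ has traces in $L^1(\G)$. \qed

\section{Transport and diffusion across singular times}\label{s:transport}

The product $u\cdot\n\omega$ is not known to be integrable, so we cannot simply multiply the vorticity equation by $\xi$. We regularize it first, following DiPerna and Lions \cite{DL}. To respect the boundary conditions, we use a heat semigroup as the mollifier and estimate the commutator by the method of Ambrosio and Trevisan \cite{AT}. In this section, $u$ may be any divergence-free field in $L^2(0,T;H^1_0)$.

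\begin{definition}\label{d:sol}
Let $\zeta\in L^2(Q)\cap L^q(0,T;W^{1,q})$, $\zeta_0\in L^1(\Om)$, $f\in L^1(Q)$, and $h\in L^1(\Sigma)$. We call $\zeta$ a \emph{Neumann solution} with data $(\zeta_0,f,h)$ if, for all $\f\in C^\infty(\overline\Om)$ and almost every $t$,
\begin{equation}\label{e:weak}
\int_\Om\zeta(t)\f=\int_\Om\zeta_0\f+\int_0^t\!\!\int_\Om\big(\zeta u\cdot\n\f-\n\zeta\cdot\n\f+f\f\big)+\int_0^t\!\!\int_\G h\f .
\end{equation}
We call it a \emph{Dirichlet solution} if $\zeta=0$ on $\Sigma$, $h=0$, and \eqref{e:weak} holds for those $\f$ that vanish on $\G$. In either case, the \emph{size} of the data is $\|\zeta_0\|_{L^1}+\|f\|_{L^1(Q)}+\|h\|_{L^1(\Sigma)}$.
\end{definition}

Let $S_\e$ be the Neumann or Dirichlet heat semigroup of $\Om$, according to the case. Its kernel is smooth up to the boundary, and it does not increase the total variation of a measure. It is strongly continuous on $L^1$, and also on $W^{1,q}$ in the Neumann case and on $W^{1,q}_0$ in the Dirichlet case. Moreover, by \cite[Chapter 3]{Lunardi},
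\begin{equation}\label{e:grad}
\|\n S_\e\f\|_{L^\infty}\lesssim\e^{-1/2}\|\f\|_{L^\infty},\qquad 0<\e\le1 .
\end{equation}

Take the heat kernel as the test function in \eqref{e:weak}. We find that $\zeta_\e=S_\e\zeta$ belongs to $W^{1,1}(0,T;C^2(\overline\Om))$, satisfies the homogeneous boundary condition, and solves
\begin{equation}\label{e:moll}
\p_t\zeta_\e+u\cdot\n\zeta_\e-\Delta\zeta_\e=S_\e f+S_\e(h\,d\sigma)+R_\e,\qquad \zeta_\e(0)=S_\e\zeta_0 .
\end{equation}
The commutator $R_\e$ is given at almost every time by
\[
\int_\Om R_\e\f=\int_\Om(u\cdot\n S_\e\zeta)\,\f+\int_\Om\zeta\,u\cdot\n S_\e\f .
\]

\begin{lemma}\label{l:comm}
As $\e\to0$, we have $R_\e\to0$ in $L^1(Q)$.
\end{lemma}

\begin{proof}
Fix a time at which $u\in H^1_0$ and $\zeta\in L^2$, and let $\f\in C_c^\infty(\Om)$. For $0<s<\e$, put $\alpha=S_s\zeta$, $\beta=S_{\e-s}\f$, and
\[
I(s)=\int_\Om(u\cdot\n\alpha)\,\beta=-\int_\Om\alpha\,u\cdot\n\beta .
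\]
Then $\int R_\e\f=I(\e)-I(0)$, and $I'(s)=-\int u\cdot(\Delta\alpha\,\n\beta+\Delta\beta\,\n\alpha)$. We have the identity
\[
\Delta\alpha\,\n\beta+\Delta\beta\,\n\alpha=\dv(\n\alpha\otimes\n\beta+\n\beta\otimes\n\alpha)-\n(\n\alpha\cdot\n\beta).
\]
Since $u$ is divergence-free and vanishes on $\G$, it follows that
\[
I'(s)=\int_\Om\n u:(\n\alpha\otimes\n\beta+\n\beta\otimes\n\alpha).
\]
Now use \eqref{e:grad} and the fact that $\int_0^\e s^{-1/2}(\e-s)^{-1/2}ds$ does not depend on $\e$. We obtain
\[
\|R_\e\|_{L^1(\Om)}\lesssim\|\n u\|_{L^2}\sup_{0<s<\e}s^{1/2}\|\n S_s\zeta\|_{L^2}.
\]
By the spectral theorem, the supremum is at most $\|\zeta\|_{L^2}$ and tends to zero with $\e$. The lemma follows by dominated convergence in time.
\end{proof}

\begin{lemma}\label{l:L1}
A Neumann or Dirichlet solution $\zeta$ has a representative in $C([0,T];L^1(\Om))$, and $\max_t\|\zeta(t)\|_{L^1}$ is at most the size of its data.
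\end{lemma}

\begin{proof}
Suppose that $z\in W^{1,1}(0,T;C^2(\overline\Om))$ satisfies either homogeneous boundary condition. Multiply $\p_tz+u\cdot\n z-\Delta z$ by $z(z^2+\eta^2)^{-1/2}$ and integrate. The transport term and the boundary term vanish, and the diffusion term is nonnegative. Letting $\eta\to0$, we get
\begin{equation}\label{e:contraction}
\max_t\|z(t)\|_{L^1}\le\|z(0)\|_{L^1}+\|\p_tz+u\cdot\n z-\Delta z\|_{L^1(Q)} .
\end{equation}
We apply this to $z=\zeta_\e-\zeta_{\e'}$. By \eqref{e:moll} and Lemma~\ref{l:comm},
\begin{equation}\label{e:cauchy}
\limsup_{\e,\e'\to0}\ \max_t\|\zeta_\e(t)-\zeta_{\e'}(t)\|_{L^1}\le2\|h\|_{L^1(\Sigma)} .
\end{equation}

In the Dirichlet case the right side is zero. In the Neumann case, let $\Phi\in C^\infty(\overline Q)$. Then $\zeta-\Phi$ is a Neumann solution with boundary datum $h-\p_n\Phi$. Replacing $\zeta$ by $\zeta-\Phi$ does not change the left side of \eqref{e:cauchy}, because $S_\e\Phi\to\Phi$ in $C([0,T];L^1)$. The functions $\p_n\Phi$ are dense in $L^1(\Sigma)$, so the left side is zero in this case too.

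Thus $\zeta_\e$ converges in $C([0,T];L^1)$, and its limit is a representative of $\zeta$. The bound follows from \eqref{e:contraction} with $z=\zeta_\e$.
\end{proof}

\section{The vorticity and the velocity gradient}\label{s:proof}

We return to the weak solution $u$ of Theorem~\ref{t:main}. Call a field $Z\in C^\infty(\overline\Om;\R^3)$ \emph{tangential} if $Z\cdot n=0$ on $\G$. We will show that tangential components of $\omega$ are Neumann solutions, and that tangential derivatives of $u$ are Dirichlet solutions. These quantities determine $\n u$.

\subsection{The equations for the tangential quantities}

\begin{lemma}\label{l:tangential}
Let $Z$ be tangential. Then $Z\cdot\omega$ is a Neumann solution, and each $Z\cdot\n u_i$ is a Dirichlet solution. Their data have size $\lesssim\cN$, with a constant that also depends on $Z$.
\end{lemma}

\begin{proof}
By \eqref{e:maxreg}, these functions belong to $L^2(Q)\cap L^qW^{1,q}$. Since $\p_iu=n_i\,\p_nu$ on $\G$, we have $Z\cdot\n u_i=0$ and $\omega\cdot n=0$ there. The initial data are $Z\cdot\curl u_0$ and $Z\cdot\n u_{0,i}$. We will verify \eqref{e:weak} with
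\begin{equation}\label{e:data}
|f|\lesssim|\n^2p|+|\n^2u|+(1+|u|+|\n u|)|\n u|,\qquad |h|\lesssim|\n p|+|\omega| .
\end{equation}
By Theorem~\ref{t:pressure}, \eqref{e:maxreg}, and the trace theorem, such data have size $\lesssim\cN$. All identities below hold at almost every time.

\smallskip
\emph{Case 1: $\zeta=Z\cdot\omega$.} Let $\f\in C^\infty(\overline\Om)$ and $\phi=\f Z$. As $u$ vanishes on $\G$, we have $\int\zeta\f=\int u\cdot\curl\phi$. This function of time is absolutely continuous, and
\begin{equation}\label{e:vort}
\frac d{dt}\int_\Om\zeta\f=\int_\Om(\Delta u-u\cdot\n u-\n p)\cdot\curl\phi .
\end{equation}
Since $p\in W^{2,1}(\Om)$, the pressure contributes $-\int_\G\f\,n\cdot(Z\times\n p)$.

For the nonlinear term, we use $u\cdot\n u=\omega\times u+\frac12\n|u|^2$, together with $\dv\omega=0$ and $u\in H^1_0$. This gives
\begin{align*}
-\int_\Om(u\cdot\n u)\cdot\curl\phi
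&=\int_\Om\omega\cdot(u\cdot\n)\phi-\int_\Om u\cdot(\omega\cdot\n)\phi\\
&=\int_\Om\zeta u\cdot\n\f+\int_\Om\f\,\big[\omega\cdot(u\cdot\n)Z+Z\cdot(\omega\cdot\n)u\big].
\end{align*}

For the viscous term, note that if $W$ is smooth and $\phi$ is tangential, then
\begin{align*}
\int_\Om(\p_iW_j\,\p_j\phi_i-\dv W\dv\phi)&=\int_\G n\cdot(\phi\cdot\n)W\\
&=-\int_\G\big[(W\cdot n)\dv_\G\phi+W\cdot(\phi\cdot\n)n\big].
\end{align*}
By density, the first and last expressions are equal for all $W\in W^{1,q}$. We take $W=\omega$ and recall that $\Delta u=-\curl\omega$ and $\omega\cdot n=0$. It follows that
\[
\int_\Om\Delta u\cdot\curl\phi=-\int_\Om\n\omega:\n\phi-\int_\G\f\,\omega\cdot(Z\cdot\n)n .
\]
Finally,
\[
\n\omega:\n\phi=\n\zeta\cdot\n\f+\f\,\n\omega:\n Z-\omega_j\,\p_iZ_j\,\p_i\f .
\]
Integrating the last term by parts produces $\f$ times $O(|\omega|+|\n\omega|)$ in $\Om$, and $\f$ times $O(|\omega|)$ on $\G$. Thus \eqref{e:vort} gives \eqref{e:weak}, with data that satisfy \eqref{e:data}.

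\smallskip
\emph{Case 2: $\zeta=Z\cdot\n u_i$.} Let $\f\in C^\infty(\overline\Om)$ vanish on $\G$, and put $\theta=-\dv(\f Z)$. Then $\int\zeta\f=\int u_i\theta$, so
\[
\frac d{dt}\int_\Om\zeta\f=\int_\Om(\Delta u_i-u\cdot\n u_i-\p_ip)\,\theta .
\]
The three terms on the right are
\begin{align*}
\int_\Om\theta\,\Delta u_i&=-\int_\Om\n\zeta\cdot\n\f-\int_\Om\f\,\big(2\,\p_jZ_m\,\p_j\p_mu_i+\Delta Z\cdot\n u_i\big),\\
-\int_\Om\theta\,u\cdot\n u_i&=\int_\Om\zeta u\cdot\n\f-\int_\Om\f\,(Z\cdot\n u-u\cdot\n Z)\cdot\n u_i,\\
-\int_\Om\theta\,\p_ip&=-\int_\Om\f\,Z\cdot\n\p_ip .
\end{align*}
Each identity follows by integration by parts when the functions are smooth. They extend by density to $u\in W^{2,q}$, to divergence-free $u\in H^1_0$, and to $p\in W^{2,1}$, respectively. We again obtain \eqref{e:weak} and \eqref{e:data}.
\end{proof}

\subsection{Continuity in $W^{1,1}_0$}
Recall that $|X|^2+\chi_*^2=1$. For each $x\in\overline\Om$, the map
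\[
O(x):\R^3\to\R^7,\qquad OW=(X\times W,\ \chi_*W,\ X\cdot W),
\]
is therefore a linear isometry, and it depends smoothly on $x$. Put $\zeta=O\omega$. The first six components of $\zeta$ have the form $Z\cdot\omega$, with the tangential fields $Z=e_m\times X$ and $Z=\chi_*e_m$. They are Neumann solutions by Lemma~\ref{l:tangential}. The last component,
\[
X\cdot\omega=\sum_i(e_i\times X)\cdot\n u_i,
\]
is a Dirichlet solution. Lemma~\ref{l:L1} shows that $\omega=O^T\zeta$ lies in $C([0,T];L^1)$, with norm $\lesssim\cN$.

To rec
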